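\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\XX}{\mathcal X}
\newcommand{\LL}{\mathcal L}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\df}{def}

\begin{document}
\title{The Strong Maximal Rank Conjecture in Large Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a general complex curve of genus $g$. Aprodu and Farkas conjectured that, when $0\le\rho(g,r,d)<r-2$, the linear series $(L,V)\in G^r_d(C)$ for which $\Sym^nV\to H^0(L^n)$ is not of maximal rank form a locus of the expected dimension. For each $r$ we prove this, in all degrees $n$, for all sufficiently large $g$. For $r\ge4$ and very ample series, the dimension statement holds for any fixed $\rho$.
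\end{abstract}
\maketitle

\section{Introduction}

Degeneration to a chain of loops turns questions about linear series on a general curve into questions about Young tableaux \cite{CDPR}. By the lifting theorems of Cartwright, Jensen and Payne \cite{CJP} and, with imposed ramification, of He \cite{He}, every tableau comes from a linear series. To study the \emph{general} series one may therefore choose the limit. Jensen and Payne proved the maximal rank conjecture for quadrics in this way \cite{JP}. Larson's proof in all degrees \cite{La} also chooses its limits. Applications to the moduli space of curves require control of \emph{all} series, and then this freedom is lost.

Let $C$ be a general curve of genus $g$ and let $\rho=g-(r+1)(g-d+r)\ge0$. For $n\ge2$ put
$$N_n=\tbinom{n+r}{r},\qquad h_n=nd+1-g,\qquad \Delta_n=|N_n-h_n|,$$
$$\Sigma_n(C)=\{(L,V)\in G^r_d(C):\ \Sym^nV\to H^0(L^n)\text{ is not of maximal rank}\}.$$
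Every component of $\Sigma_n(C)$ has dimension at least $\rho-1-\Delta_n$. The \textbf{strong maximal rank conjecture} \cite[Conjecture 5.4]{AF} says that this is the dimension of $\Sigma_n(C)$ when $\rho<r-2$. For $\rho=0$ it follows from \cite{La} and the irreducibility theorem of \cite{EH87}. For $\rho>0$, earlier work has concentrated on quadrics \cite{FO,CGZ,FJP,LOTZ,Ro}. Two such cases are a main step in the proof that $\overline{\mathcal M}_{22}$ and $\overline{\mathcal M}_{23}$ are of general type \cite{FJP}. We show that in each $\PP^r$ the conjecture can fail for only finitely many $(g,d)$.

\begin{thm}\label{main}
For every $r\ge3$ there is $g_0(r)$ with the following property. Let $C$ be a general curve of genus $g\ge g_0(r)$, let $0\le\rho<r-2$, and let $n\ge2$. If $\Delta_n\ge\rho$, then $\Sigma_n(C)$ is empty. Otherwise it is nonempty of pure dimension $\rho-1-\Delta_n$.
\end{thm}

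We do not compute $g_0(r)$, and we make no claim in smaller genus. The condition $\rho<r-2$ ensures that every $g^r_d$ on $C$ is very ample \cite{Fa}. For $r\ge4$ this is its only role.

\begin{thm}\label{ample}
Fix $r\ge4$ and $\rho\ge0$. If $g$ is sufficiently large and $\rho(g,r,d)=\rho$, then for all $n\ge2$ every component of $\Sigma_n(C)$ that contains a very ample series has dimension $\rho-1-\Delta_n$.
\end{thm}

The proof begins by recovering, up to a bounded error, the freedom to choose a limit. A \textbf{piece} on a curve $Y\subset\PP^r$ is a rational normal curve through $r+2$ points of $Y$.

\begin{thm}\label{tower}
Fix $r\ge4$ and $\rho\ge0$. There is a constant $b_0$ with the following property. Let $\Sigma$ be any family of smooth nondegenerate curves in $\PP^r$ of genus $g$ and degree $d$, with $\rho(g,r,d)=\rho$, that dominates $\mathcal M_g$. Then there are families $\ZZ_0,\dots,\ZZ_K$ of integral nondegenerate rational curves, with $d-rK\le b_0$, such that:
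\begin{enumerate}
\item a general member of $\ZZ_K$ is contained in a limit of $\Sigma$;
\item for $i<K$, the union of a general member of $\ZZ_i$ and a general piece on it is contained in a limit of $\ZZ_{i+1}$.
\end{enumerate}
\end{thm}

This is proved in Section 3 using the cuspidal rational curves of \cite{EH83}. It shows that a component of the failure locus degenerates to a union of pieces of our choice, plus an uncontrolled part of bounded degree. In Section 4 we determine the Hilbert function of such a union up to $O(n^2)$, whatever the uncontrolled part is. In Section 5 we let $n^2\log n$ of the pieces acquire embedded points. These absorb the error and force the codimension of the failure locus to be $\Delta_n+1$. The use of $(r+2)$-secant rational normal curves goes back to \cite{Se,BE}. Specializing into a quadric and creating embedded points are methods of Hartshorne and Hirschowitz \cite{HH}.

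\subsection*{Conventions}
We work over $\CC$, and fix $r\ge4$ and $\rho\ge0$. Put $s=g-d+r$, so that $g=(r+1)s+\rho$ and $d=r(s+1)+\rho$. The word ``bounded'' and the symbols $O$ and $o$ allow constants depending only on $r$ and $\rho$. A \textbf{family} of curves in $\PP^r$ is an irreducible $\mathrm{PGL}_{r+1}$-invariant subvariety of the Hilbert scheme, and a \textbf{limit} is a point of its closure. We write $\chi_X(\nu)=\chi(\OO_X(\nu))$ and $I_X(\nu)=H^0(\II_X(\nu))$. We call $X$ \textbf{$\nu$-normal} if $H^1(\II_X(\nu))=0$.

\section{Preliminaries}
This section collects facts about pieces and three lemmas on independent conditions.

\subsection{Pieces}\label{pieces}
Let $Y$ be a reduced curve with nondegenerate components, and let $R$ be a piece through $\Gamma=\{x_1,\dots,x_{r+2}\}\subset Y$. The components carrying the $x_i$ are the \textbf{parents} of $R$, and $R$ is their \textbf{child}. A piece is determined by $\Gamma$ and the moduli of $(R,\Gamma)$, so the pieces with given parents form an irreducible variety.

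We have $N_R\cong U\otimes\OO_{\PP^1}(r+2)$ with $\dim U=r-1$, so $N_R(-\Gamma)$ is trivial. Hence a general piece through $\Gamma$ has a general tangent at $x_1$ and passes through a general point of $\PP^r$. Away from $\Gamma$ it misses any given curve. So a general piece meets $Y$ only in $r+2$ nodes and adds $r\nu-r-1$ to $\chi_Y(\nu)$.

The tangent to the parent at $x_i$ gives a vector $u_i\in U$. In a coordinate $t$ on $R$ with $t(x_i)=t_i$, the tangent space to the variety of pieces is
$$T_R=\Big\{\Big(u+\sum_i\frac{c_iu_i}{t-t_i}\Big)\prod_i(t-t_i):\ u\in U,\ c_i\in\CC\Big\}\subset H^0(N_R).$$
Call $R$ \textbf{mobile} if the $u_i$ span $U$. Then $T_R\to N_R|_D$ is onto for every divisor $D$ of degree two disjoint from $\Gamma$. Thus, with its parents fixed, a general mobile piece passes through a general point in a general direction. Moreover, any two of its points on a smooth quadric $Q$ form a general point of $Q\times Q$. If the parents pass through independent general points in general directions, then a general child is mobile.

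We also use \textbf{pinched pieces}, which are rational normal curves through $r+3$ points of $Y$. Their deformations are the sections $\sum c_iu_i\prod_{j\ne i}(t-t_j)$. For general $u_i$ these generate $N_R$ away from the $r+3$ points. If $r=4$ they also surject onto $N_R|_D$, as one sees by taking $u_1,u_2,u_3$ and $u_4,u_5,u_6$ to be the same basis.

\begin{lem}\label{quadric}
A smooth quadric $Q\subset\PP^r$ contains an irreducible $\mathrm{SO}(Q)$-invariant variety of rational normal curves which has a member through $r+2$ general points of $Q$. Given $r+3$ general members, there is a further member meeting each of them in exactly one node.
\end{lem}
\begin{proof}
By \cite[Corollary 3.8]{CR} there is $R\subset Q$ with $N_{R/Q}\cong\OO_{\PP^1}(r+1)^{r-2}$. This bundle has no $H^1$ after twisting down by $r+2$ points, which gives the first claim.

Choose points $x_1,\dots,x_{r+3}\in R$ and a general translate $R_i$ of $R$ through each $x_i$. Kleiman's theorem for the stabilizer of $x_i$ shows that the union is nodal with no further intersections. The cokernel of $H^0(N_{R/Q})\to\bigoplus N_{R/Q}|_{x_i}$ has dimension $r-2$, and each summand maps onto it. So the tangents of the $R_i$ span the cokernel, and $R$ can follow any small deformation of the $R_i$ in $Q$.
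\end{proof}

\subsection{Independent conditions}
The first lemma is the stationarity argument of \AA dlandsvik, in the form given by Blomenhofer and Casarotti \cite{BC}.

\begin{lem}\label{translates}
Let a connected algebraic group act irreducibly on $H$, and fix $p$ subspaces of dimension at most $m$. Any collection of general translates of these subspaces of total dimension less than $\dim H-pm^2$ is independent.
\end{lem}
\begin{proof}
Otherwise some member $A$ meets the span of the others. Let $S_j$ be that span enlarged by $j$ new general translates of each type. Then $A\cap S_j=A\cap S_{j+1}\neq0$ for some $j<m$. It follows that $A\cap S_j$ is unchanged when one summand of $S_j$ is replaced by a new general translate. So it does not depend on the general choice of $S_j$. Hence $S_j$ contains all translates of $A\cap S_j$, and $S_j=H$. This contradicts the bound on dimensions.
\end{proof}

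The second lemma uses Abel's method of solving functional equations by differentiation.

\begin{lem}\label{web}
Let $y_0,\dots,y_m\colon T\to Q$ be maps of irreducible varieties such that $(y_i,y_j)$ is dominant for all $i\ne j$. There is a constant $c=c(m,\dim Q)$ such that, for any space $\mathcal K\subset\CC(Q)$ of dimension greater than $c$ and general $t$, the points $y_i(t)$ impose independent conditions on $\mathcal K$.
\end{lem}
\begin{proof}
Suppose $\sum a_i\,y_i^*F=0$ for all $F\in\mathcal K$, with $a_i\in\CC(T)$ and, say, $a_0=1$. Fix a transcendence basis of $\CC(Q)$, and let $\partial$ be one of its partial derivatives. For $j\ge1$ choose a derivation $\partial_j$ of $\CC(T)$ that kills $y_j^*\CC(Q)$ and acts as $\partial$ on $y_0^*\CC(Q)$.

We eliminate $y_1,\dots,y_m$ in turn. When we reach $y_j$, its terms are boundedly many derivatives of $F$ at $y_j$, with coefficients in $\CC(T)$. Some monic operator in $\partial_j$ of bounded order kills all these coefficients. Applying it removes $y_j$ and does not bring back the earlier points. The term at $y_0$ remains a monic operator in $\partial$ of bounded order.

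At the end, apply a $\CC(Q)$-linear projection $\CC(T)\to y_0^*\CC(Q)$ to the coefficients. So $\mathcal K$ satisfies a monic ordinary differential equation of bounded order in each coordinate. This bounds its dimension.
\end{proof}

\begin{lem}\label{gotz}
Let $\QQ$ be a sheaf on $\PP^r$ with Hilbert polynomial $bt+b'$, and suppose $\QQ(m)$ is generated by a space of sections $H$. Then $bm+b'\ge-b^2$. For $t\ge m+bm+b'+2b^2$ we have $H^1(\QQ(t))=0$, and $H\otimes H^0(\OO(t-m))\to H^0(\QQ(t))$ is onto.
\end{lem}
\begin{proof}
Adding generators one at a time filters $\QQ(m)$ by structure sheaves of subschemes, with Hilbert polynomials $b_jt+\chi_j$. By Gotzmann's theorem \cite{Go}, $\chi_j\ge b_j(3-b_j)/2$, and the $j$th ideal is $(\chi_j+\binom{b_j}2)$-regular. Now use $\sum b_j=b$ and $\sum\chi_j=bm+b'$.
\end{proof}

\section{Degenerating a dominant family of linear series}
In this section we prove Theorem \ref{tower}.

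Let $V\subset H^0(\OO_{\PP^1}(d))=\CC[t]_{\le d}$ have dimension $r+1$. With a choice of basis, it defines an image curve $C_V\subset\PP^r$. If $V$ has vanishing sequence $a_0<\dots<a_r$ at $y$, its Wronskian vanishes there to order $\sum(a_i-i)$, the \textbf{weight} of $y$. The weights add up to $(r+1)(d-r)$, and the Wronski map is finite \cite{EH83}. Points of positive weight are called \textbf{roots}. Put $\df(y)=\sum(a_i-a_0-i)$. A root is a \textbf{pure base point} if $\df(y)=0$. It is a \textbf{cusp} if its sequence is $(0,2,3,\dots,r+1)$. A cusp has weight $r$ and $\df=r$.

Let $W$ be a closed irreducible $\mathrm{PGL}_2$-invariant variety of such spaces, and let $\kappa(W)$ be the number of distinct roots of a general member. We label the roots by passing to a finite cover. Then $W$ is finite over $(\PP^1)^{\kappa(W)}$, so $\dim W\le\kappa(W)$. Under specialization, a root that collides with no other keeps its weight, and hence its vanishing sequence.

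\begin{lem}\label{absorb}
Let $y$ be a root of the general member of $W$ that is not a pure base point. There is an irreducible invariant divisor $W_1\subset W$ on which some other root collides with $y$, and for which one of the following holds:
\begin{enumerate}
\item $\kappa(W_1)\le\kappa(W)-2$;
\item the only collision is between $y$ and one root $x$, which is not a pure base point; and if $x$ is a cusp, then $\df(y)$ drops by one.
\end{enumerate}
\end{lem}
\begin{proof}
We work on the complete variety $W_\infty=W\cap\{y=\infty\}$, with its action of the affine group. Let $n_0<\dots<n_r$ be the degrees occurring in $V$. The Wronskians of $r$-tuples from $V$ span a space of dimension $r+1$. For general $V$ they have a common zero of some order $e_x$ at each root $x\neq y$. Here $e_x=r-1$ at a cusp, and $e_x=re$ at a pure base point of order $e$. Divide by $G=\prod(t-x)^{e_x}$, omitting factors with $x=\infty$. This gives a space $V^\dagger$ that varies algebraically over all of $W_\infty$. Its degrees are
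$$m_i=\sum_jn_j-\tbinom r2-\deg G-n_i.$$

For general $V$, let $j\ge1$ be minimal with $n_j>n_{j-1}+1$, and put $m=m_{j-1}$. Since $0\le m_j\le m-2$, all monic polynomials of degree $m$ in $V^\dagger$ have the same coefficient $\gamma$ of $t^{m-1}$. The substitution $t\mapsto t+a$ adds $ma$ to $\gamma$. So $\gamma$ is nonconstant, and it has a pole along a prime divisor of the normalization of $W_\infty$. This divisor is invariant under the affine group. Its image determines $W_1$.

Degrees can only drop under specialization, and $\gamma$ is regular wherever $m_0,\dots,m_{j-1}$ keep their general values. So one of these drops on $W_1$. No $m_i$ changes if no root reaches $\infty$, or if a pure base point does so alone.

It remains to treat a cusp reaching $\infty$ alone. Then $\sum n_i$ drops by $r$ and $\deg G$ drops by $r-1$. If $n_i$ drops by $\delta_i\ge0$, then $m_i$ drops by $1-\delta_i\ge0$. So exactly one $\delta_i$ is zero, the rest equal one, and the exceptional index is less than $j\le r$. Hence $\df(y)=\sum_i(n_r-n_i-r+i)$ drops by one.
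\end{proof}

For a finite set $I$, let $\mathcal A_{d,I}$ be the projective set of tuples $(V,(p_i,q_i)_{i\in I})$ such that the restriction of $V$ to each divisor $p_i+q_i$ has rank at most one. If $p_i=q_i$ we write $z_i$ for this point. It has weight at least $r$, with equality exactly when it is a cusp.

A \textbf{stage} is a pair of closed irreducible sets $W\subset Z\subset\mathcal A_{d,I}$ such that $W$ is $\mathrm{PGL}_2$-invariant, $p_i=q_i$ on $W$, and the $z_i$ are distinct cusps at a general point of $W$. We call these the \textbf{marked cusps}. Put
$$M=(r+1)(d-r)-r|I|,\qquad c(Z)=2|I|+M-\dim Z.$$
Near a general point of $W$, the locus in $Z$ where all $p_i=q_i$ has dimension at most $|I|+M$, because the Wronski map is finite. It is cut out by $|I|$ equations. Hence $c(Z)\ge0$. The curves $C_V$, for $V$ general in $Z$, form a family $\ZZ(Z)$.

\begin{lem}\label{peel}
Let $(Z,W)$ be a stage with $0,\dots,r\in I$. Let $W'$ be a component of $W\cap\{z_0=\dots=z_r\}$ of codimension $r$ in $W$. Suppose its general member is $(t-z_0)^rV'$, where $V'$ has weight zero at $z_0$ and the other $z_i$ remain distinct cusps. Let $W''\subset\mathcal A_{d-r,I\setminus\{0,\dots,r\}}$ be the closure of the set of these $V'$.

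Then there is a stage $(Z'',W'')$ with $c(Z'')\le c(Z)$ such that a general member of $\ZZ(Z'')$ is contained in a limit of $\ZZ(Z)$. If $c(Z'')=c(Z)$, the same holds for its union with a general piece.
\end{lem}
\begin{proof}
All indices run from $0$ to $r$. Write $y=q_0$ and $D_i=p_i+q_i$. The $D_i$ are disjoint at a general point of $Z$. Since $M$ does not change, the inequality to be proved is $\dim Z''\ge\dim Z-2r-2$.

\emph{Local equations.} Work near a point of $Z$ where all $p_i,q_i$ equal $y\ne\infty$ and $V$ has vanishing sequence $(r,\dots,2r)$ at $y$. Nearby, $E=V+\CC[t]_{<r}$ has dimension $2r+1$ and restricts isomorphically to every divisor of degree $2r+1$ close to $y$. Put $\Pi=\prod(t-p_i)(t-q_i)$. The functionals on $\CC[t]/\Pi$ that kill $E$ form a line, spanned by $f\mapsto\sum_i\Res_{D_i}(fw\,dt/\Pi)$. Here $w$ varies regularly. It is a unit near $y$, since the functional factors through no smaller divisor.

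When the $D_i$ are disjoint, each carries a nonzero functional that kills $V$. These $r+1$ functionals are dependent on the $r$-dimensional space $E/V$. Their dependence must be the functional just found. Therefore
\begin{equation}\label{res}
\Res_{D_i}(fw\,dt/\Pi)=0\qquad\text{for all }f\in V\text{ and all }i.
\end{equation}

Blow up the small diagonal of $(\PP^1)^{2r+2}$, and then the strict transform of $\{q_0=\dots=q_r\}$. Call the exceptional divisors $B_1$ and $B_2$; both have dimension $2r+1$. In local coordinates $p_i=y+\tau a_i$ and $q_i=y+\tau b_i$, with $B_1=\{\tau=0\}$. Near $B_2=\{\tau'=0\}$ we have $b_i=\tau'e_i$. Let $\widetilde Z$ be the strict transform of $Z$. We study two kinds of points of $\widetilde Z$ in our neighbourhood.

(i) \emph{Points over $B_1$ where $a=b$ has distinct entries.} The map $f\mapsto(\Res_{a_i}f\,dx/\prod(x-a_j)^2)_i$ is injective on $\CC[x]_{<r}$. Indeed, a form in its kernel has a primitive with at most $r+1$ poles and a zero of order $r+2$ at infinity. Substitute $t=y+\tau x$ in \eqref{res}. It follows that the $j$th Taylor coefficient of $fw$ at $y$ is $O(|\tau|^{r-j})$ for $j<r$. So near such a point, $V$ is divisible by $(t-y)^r$ over $B_1$.

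(ii) \emph{Points over a general point of $B_1\cap B_2$.} Here \eqref{res} reads
\begin{equation}\label{bubble}
f(q_i)=\tau'^{\,r}\cdot(\text{unit})\cdot f(p_i).
\end{equation}
Write $f=\sum f_j(t-y)^j$ and $\alpha=\max_{j<r}|f_j\tau^j|$. Inverting the Vandermonde matrix of the $e_i$ gives $f_j(\tau\tau')^j=O(|\tau'|^r(\alpha+|\tau|^r))$ for $j\le r$. Hence $\alpha=O(|\tau|^r)$, and $f_j=O(|\tau\tau'|^{r-j})$. So near such a point, $V=(t-y)^rV'$ over $B_2$.

Now approach a point over $B_2$ with $\tau\neq0$. Along a subsequence, $f(y+\tau\tau'x)/(\tau\tau')^r$ tends to a polynomial of degree at most $r$ whose coefficient of $x^r$ is $f_r$. By \eqref{bubble}, its value at $e_i$ is a fixed nonzero multiple of $f(p_i)$. The evaluations at the $p_i$ are independent on $V'$. So these polynomials parametrize a rational normal curve, which sends $\infty,e_0,\dots,e_r$ to the images of $y,p_0,\dots,p_r$ on $C_{V'}$. Its union with $C_{V'}$ lies in a limit of $\ZZ(Z)$.

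\emph{Dimension count.} Because $W'$ is a component of codimension $r$, every direction of approach to the diagonal $z_0=\dots=z_r$ occurs in $W$ at a general point of $W'$. So $\widetilde Z$ has points of kind (i) over a general point of $W'$. Take a component of the pullback of $B_1$ through them; it has dimension $\dim Z-1$. Division by $(t-y)^r$ embeds it in $Z_1\times B_1$, where $Z_1\supset W''$ is its image in $\mathcal A_{d-r,I\setminus\{0,\dots,r\}}$. Hence $\dim Z_1\ge\dim Z-2r-2$. If the inequality is strict, take $Z''=Z_1$.

Otherwise the component is all of $Z_1\times B_1$. It contains $W''\times(B_1\cap B_2)$, whose general point is of kind (ii). Take a component of the pullback of $B_2$ containing this set. As before it embeds in $Z_2\times B_2$, with $Z_2\supset W''$ and $\dim Z_2\ge\dim Z-2r-2$. Take $Z''=Z_2$. If equality holds, the component is $Z_2\times B_2$. Then $V'$, $y$, the $p_i$ and the $e_i$ are all general, so the curve found in (ii) is a general piece.
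\end{proof}

\begin{proof}[Proof of Theorem \ref{tower}]
Let $|I|=g$. Consider the closed invariant subset of $\mathcal A_{d,I}$ on which $C_V$ is contained in a limit of $\Sigma$. It dominates $(\PP^1)^{2g}$. To see this, specialize a general curve to a general $g$-nodal rational curve. A series from $\Sigma$ specializes to $r+1$ sections of a rank one torsion-free sheaf of degree $d$. Pull these back to $\PP^1$, and add a base point at $p_i$ for each node at which the sheaf is not locally free.

Let $Z$ be a dominant component. Let $W$ be a component of $Z\cap\{p_i=q_i\text{ for all }i\}$ that dominates $(\PP^1)^g$. The total weight is $rg+\rho$, so at most $\rho$ of the $z_i$ fail to be cusps. Forgetting their indices gives a stage with $M$ and $c(Z)$ bounded and $\kappa(W)-\dim W\le\rho$.

We perform \emph{rounds} until $I$ is empty. In a round, choose a marked cusp $y$ and apply Lemma \ref{absorb} repeatedly until $y$ is a pure base point. Call a step \emph{ordinary} if it is of type (2) and $x$ is a marked cusp. Let $W'$ be the variety reached at the end of the round.

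If all steps were ordinary, there were $r$ of them, and $y$ is a pure base point of order $r$. If also $W'$ is a component of the locus where these $r+1$ cusps coincide, we apply Lemma \ref{peel}. If it is not, we enlarge $W'$ to a component, which leaves $\kappa$ and the vanishing sequences unchanged. In every round in which Lemma \ref{peel} is not applied, we replace $W$ by $W'$ and forget the indices that no longer mark cusps. This does not change $\ZZ(Z)$.

Let $\beta$ count the roots other than $y$ that are neither marked cusps nor pure base points. The number $2(\kappa(W)-\dim W)+\beta\ge0$ starts at most at $3\rho$ and never increases. It drops at each step that is not ordinary and at each enlargement. So there are at most $3\rho$ such events. Each involves at most $2\rho+2$ roots. It is followed in its round by at most $\df(y)$ consecutive ordinary steps, and $\df(y)$ is at most the total weight outside the marked cusps. By induction on the events, this weight and the number of forgotten indices stay bounded.

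Thus Lemma \ref{peel} is applied $s-O(1)$ times. Forgetting an index raises $c(Z)$ by at most $r$, and $c(Z)\ge0$ throughout. So $c(Z'')=c(Z)$ in all but boundedly many applications. Let $K=s-O(1)$ be the number of applications with equality. Take $\ZZ_K$ to be the initial family, and $\ZZ_{K-1},\dots,\ZZ_0$ to be the families these applications produce.
\end{proof}

Any piece on a limit of $\ZZ_i$ is a limit of general pieces on general members of $\ZZ_i$. By induction we obtain the following.
\begin{itemize}
\item[$(*)$] If $j\le K-i$ pieces are attached successively to a general member of $\ZZ_i$, with any choice of parents, the union lies in a limit of $\ZZ_{i+j}$. If $i+j=K$, it lies in a limit of $\Sigma$.
\end{itemize}

\section{Hilbert functions of unions of pieces}
We now choose the parents, and estimate the Hilbert function of the resulting curve.

Start with an integral nondegenerate curve $C_0$ of degree at most $b_0$. Any $r+2$ general pieces on $C_0$ pass through $r+2$ general points, so a general child of theirs is a general rational normal curve. Construct $r+2$ independent such curves. The resulting bounded union is the \textbf{seed}.

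Fix a large power of two $\Lambda$, depending only on $r$ and $b_0$, and put $\e=2(r+2)/\Lambda$. Attach general pieces $R_1,R_2,\dots$ as follows. For $i<\Lambda$, the parents of $R_i$ are the $r+2$ general curves in the seed. If $\Lambda\le2^a\le i<2^{a+1}$, they form the \textbf{block}
$$R_{(r+2)\beta+1},\dots,R_{(r+2)(\beta+1)},\qquad \beta=2^a/\Lambda+(i\bmod 2^a/\Lambda).$$
Let $X_k$ be the union of the seed and $R_1,\dots,R_k$. By induction every $R_i$ is mobile. Each block has at most $\Lambda$ children, and the parents of $R_i$ have index at most $\e i$. For $k\ge4\Lambda$, the last $\lfloor k/4\Lambda\rfloor$ pieces have distinct blocks.

Given $J=o(k)$, divide the last $(r+3)J$ pieces into $J$ groups of $r+3$. Form $X^\circ$ by attaching a general piece to the first $r+2$ members of each group. Alternatively, attach a general pinched piece to all $r+3$ members, and let $x_j$ be its node with the last member of the $j$th group. We allow three scheme structures at $x_j$:
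\begin{itemize}
\item type 0 is the reduced node;
\item in type 1, the equations must also have zero derivative at $x_j$ in one general direction;
\item in type 2, they must have zero differential at $x_j$.
\end{itemize}
These add $0$, $1$ and $r-2$ to $\chi$. A group, with its pinched piece and this structure, is a \textbf{cluster}. The curves $X_k$, $X^\circ$ and the pinched curves are called \textbf{configurations}, and they are always taken general. They have $H^1(\OO(\nu))=0$ for all $\nu$ beyond a fixed bound. For such $\nu$, deleting a childless piece preserves $\nu$-normality.

An \textbf{enlargement} of a configuration $X'$ is a subscheme $X\supset X'$ of $\PP^r$ with $\chi_X(t)-\chi_{X'}(t)=bt+b'$, where $b\le b_0$ and $b'$ is bounded above. We write $\QQ=\II_{X'}/\II_X$.

\begin{lem}\label{excess}
The support of $\QQ$ meets boundedly many components of $X'$. The number $b'$, the regularity of $\QQ$ and the multiplicities of $X$ are bounded. Once these components are fixed, $\QQ$ moves in a variety of bounded dimension.
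\end{lem}
\begin{proof}
Each component of $X'$ meets boundedly many others. Let $S$ be an integral curve of degree at most $b_0$ that is not a component. By \S\ref{pieces}, meeting $S$ is a proper condition on each piece once the earlier ones are fixed. So meeting $S$ with $m$ given pieces has codimension at least $m$. Hence for general $X'$, the number of pieces meeting $S$ is at most the dimension of the Chow variety of such curves.

The largest pure one-dimensional quotient of $\QQ$ is therefore a quotient of the ideal of a bounded part of $X'$. By Lemma \ref{gotz} its Euler characteristic is bounded below. So the zero-dimensional subsheaf of $\QQ$ has bounded length. Thus $\QQ$ itself is a quotient, with bounded Hilbert polynomial, of the ideal of a bounded part of $X'$. The claims follow.
\end{proof}

Fix a general quadric $Q$ and put $\tau_\nu=N_\nu-N_{\nu-2}$. Let $X$ be a configuration, possibly with some childless pieces and clusters deleted. Call $R_i$ \textbf{low} if $i\le\delta\nu^{r-1}$, where $\delta=\delta(r)>0$ is chosen below. We require $\e\le\delta$. A \textbf{layer} is a set of childless pieces and clusters whose blocks are distinct and low. If $r\ge5$, we require it to contain all the clusters of $X$.

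Choose a point of $Q$ on each parent of the layer. By mobility these points are jointly general, even together with any one further point of $X\cap Q$ outside the layer and the seed. By Lemma \ref{quadric} we can specialize the layer to a general union $A\subset Q$ through them, with the type 1 directions tangent to $Q$. No new intersections appear, so the specialization is flat. For the specialized curve we have
$$0\to\II_{X_{\rm res}}(\nu-2)\to\II_X(\nu)\to\II_{T,Q}(\nu)\to0.$$
The residual $X_{\rm res}$ is the rest of $X$, which is still general, together with the point $x_j$ of each type 2 cluster in the layer. Such points will be included in the next layer, which will have different blocks. The trace $T$ consists of $A$ and the points where the rest of $X$ meets $Q$.

\begin{lem}\label{trace}
There are $\delta>0$ and $c_0$, depending only on $r$, with the following property. Let $\nu$ be large and $\chi_A(\nu)\le(1-\frac1{2r})\tau_\nu$. Then $H^1(\II_{T,Q}(\nu))=0$ if $\chi_T(\nu)\le\tau_\nu-c_0$, and $H^0(\II_{T,Q}(\nu))=0$ if $\chi_T(\nu)\ge\tau_\nu+c_0$.
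\end{lem}
\begin{proof}
Choose $0<\gamma<1$ with $(1-\gamma)^{r-1}>1-\frac1{2r}$, and put $\nu_1=\lfloor(1-\gamma)\nu\rfloor$. The group $\mathrm{SO}(Q)$ acts irreducibly on $H^0(\OO_Q(\nu_1))^*$. Each member of $A$ spans a subspace of dimension $O(\nu)$, and $\nu^2=o(\tau_\nu)$. So $A$ is $\nu_1$-normal by Lemma \ref{translates}, and its ideal is generated in degree $\nu_1+1$.

Let $P$ be the set of points of $T\setminus A$ on the seed and the low pieces. Apply Lemma \ref{web} to one piece at a time. For small $\delta$ this shows that $P$ imposes independent conditions in degree $\nu-\nu_1-1$. Multiply by a form in $I_A(\nu_1+1)$ that vanishes nowhere on $P$. It follows that $A\cup P$ is $\nu$-normal.

Now add the remaining pieces in order. Each is general given $A$ and the earlier pieces. By \S\ref{pieces}, Lemma \ref{web} applies to each, including the pinched ones when $r=4$. So each imposes $2r$ independent conditions while the remaining space of sections has dimension greater than $c$. After that, each imposes at least one condition until the space is zero.
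\end{proof}

If $\chi_X(\nu)=\phi N_\nu$ with $\phi$ bounded, then
\begin{equation}\label{points}
2\deg X=(\phi/r+o(1))\,\tau_\nu.
\end{equation}
Hence, when $\phi\ge3/4$ and $\chi_T(\nu)\le\tau_\nu+O(\nu)$, the hypothesis on $\chi_A$ holds automatically. Adding a member to a layer changes $\chi_T(\nu)$ by $O(\nu)$.

\begin{prop}\label{approx}
There is a constant $c_1$ such that, for large $\nu$, the curve $X_k$ is $\nu$-normal if $\chi_{X_k}(\nu)\le N_\nu-c_1\nu^2$, and $I_{X_k}(\nu)=0$ if $\chi_{X_k}(\nu)\ge N_\nu+c_1\nu^2$.
\end{prop}
\begin{proof}
The curve $X_{4\Lambda}$ is normal in two consecutive large degrees. Suppose $X_k$ is $(\nu-2)$-normal. Take the largest $a\le k/4\Lambda$ for which the last $a$ pieces of $X_{k+a}$ satisfy $\chi_A\le(1-\frac1{2r})\tau_\nu$ and $\chi_T\le\tau_\nu-c_0$. Their parents are low, so $X_{k+a}$ is $\nu$-normal.

Repeat this step. By \eqref{points}, $a\ge\min(\lfloor k/4\Lambda\rfloor,c'\nu^{r-2})$ for some $c'>0$. So $k$ eventually has order $\nu^{r-1}$, and the bound $a\le k/4\Lambda$ ceases to matter. From then on $\chi_T\ge(1-\frac1{2r})\tau_\nu-O(\nu)$. So eventually $\phi\ge3/4$, and the bound on $\chi_A$ also ceases to matter. After that, $N_\nu-\chi_{X_k}(\nu)$ grows by $O(\nu)$ at each step. This proves the first claim.

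We prove the second claim for all $\nu\ge1$ by induction. For bounded $\nu$ it holds if $c_1$ is large, since each piece passes through a general point. For large $\nu$, take the smallest layer of last pieces with $\chi_T\ge\tau_\nu+c_0$. If it is nonempty, then $k\le\tau_\nu$, so its parents are low, and $\chi_T\le\tau_\nu+O(\nu)$. If it is empty, then $\chi_{X_k}(\nu-2)\ge(1-3/\nu)\chi_{X_k}(\nu)$. In both cases $\chi_{X_{\rm res}}(\nu-2)\ge N_{\nu-2}+c_1(\nu-2)^2$ when $c_1$ is large. Lemma \ref{trace} completes the induction.
\end{proof}

\begin{prop}\label{robust}
Let $n\to\infty$ and $J=\lceil n^2\log n\rceil$. Let $X'$ be a pinched configuration with $\chi_{X'}(n)=(1+o(1))N_n$. There is $E=O(n^2)$ such that:
\begin{enumerate}
\item if $\chi_{X'}(n)\ge N_n+E$, then $I_{X'}(n)=0$;
\item if all types are $0$ or $1$ and $\chi_{X'}(n)\le N_n-E$, then every enlargement of $X'$ is $n$-normal.
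\end{enumerate}
\end{prop}
\begin{proof}
Remove layers from the end, clusters first. Each time make $\chi_T$ differ from $\tau_\nu$ by $O(n)$, on the side required by Lemma \ref{trace}. If $r\ge5$, all clusters fit in the first layer. After $O(\log n)$ layers we reach some $X_{k'}$ and apply Proposition \ref{approx}. This proves (1), and shows in (2) that $X'$ is $n$-normal. These layers use only the last $n^{r-2}\log^2n$ pieces.

Suppose that a general $X'$ has an enlargement that is not $n$-normal. Then some nonzero $\eta\in H^0(\QQ(n))^*$ kills the image of $I_{X'}(n)$. Let $\LL$ be the set of pieces $R_i$ with $i>\e k$ that miss the support of $\QQ$ and share no block with the last $n^{r-2}\log^2n$ pieces. They are childless. Let $Y$ be the rest of $X'$. Since $X'$ is $n$-normal,
$$I_Y(n)/I_{X'}(n)=\bigoplus_{i\in\LL}H^0(\OO_{R_i}(n)(-\Gamma_i)).$$
The sheaf $\QQ$ is also a quotient of $\II_Y$. So $\eta$ induces a functional $\bar\eta=\sum\lambda_i$ on this space.

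\emph{Only $O(n)$ of the $\lambda_i$ are nonzero.} Otherwise we can find $M=(b_0+1)n+1$ pieces in $\LL$ with distinct blocks and $\lambda_i\ne0$. For a normal field $v$, write $\partial_vG$ for the derivative of an equation $G$ along $v$. We claim that for any nonzero functionals $\lambda_i$ on these $M$ pieces, there are $v_i\in T_{R_i}$ making the functionals $G\mapsto\lambda_i(\partial_{v_i}G)$ independent on $I_{X'}(n)$.

This is an open condition on $n$-normal curves, so we may specialize. Repeat the argument of the first paragraph, including the $M$ pieces in both of the first two layers. This costs $O(Mn)=O(n^2)$, which we include in $E$. It shows that the union of the first residual and the $M$ pieces is $(n-2)$-normal, and that the specialized $X'$ is $n$-normal. So $I_{X'}(n)$ contains forms $G=QG'$, where $G'$ has arbitrary restrictions in the $M$ spaces $H^0(\OO_{R_i}(n-2)(-\Gamma_i))$. For these forms, $\partial_vG=(\partial_vQ)G'$ on $R_i$. The sections $\partial_vQ$, for $v\in T_{R_i}$, have no common zero; at $\Gamma_i$ this holds because the parents are transverse to $Q$. So the products $(\partial_vQ)G'$ span $H^0(\OO_{R_i}(n)(-\Gamma_i))$. The claim follows.

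Now let $(X',\QQ,\eta)$ be a general point of an irreducible variety that dominates the space of configurations and on which $\LL$ is constant. Hold $Y$ fixed. By Lemma \ref{excess}, $\bar\eta\in I_Y(n)^*$ moves in a variety of dimension at most $b_0n+O(1)<M$. By generic smoothness, each $v_i$ lifts to a tangent vector. The derivative of $\bar\eta$ along this lift restricts on $I_{X'}(n)$ to $G\mapsto\lambda_i(\partial_{v_i}G)$. These $M$ derivatives are independent, a contradiction.

\emph{Conclusion.} Let $Y'$ be the union of $Y$ and the pieces with $\lambda_i\ne0$. Then $\eta$ kills $I_{Y'}(n)$. The scheme $Y'$ consists of $X_{\lfloor\e k\rfloor}$ and $O(n^{r-2}\log^2n)$ further childless pieces and clusters. Put $m=\lfloor n/(b_0+2)\rfloor$. Take $\e$ so small, in terms of $r$ and $b_0$, that in all degrees $\nu\ge m/2$ the curve $X_{\lfloor\e k\rfloor}$ is low and has $\chi\le N_\nu/2$.

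Starting in degree $m-1$, remove the further pieces and clusters in $O(\log^2n)$ layers with $\chi_A\le\tau_\nu/2$. By Lemma \ref{trace} and Proposition \ref{approx}, $Y'$ is $(m-1)$-normal. So $I_{Y'}(m)$ generates $\II_{Y'}(m)$, and hence its quotient $\QQ(m)$. By Lemma \ref{gotz}, $I_{Y'}(n)\to H^0(\QQ(n))$ is onto. Thus $\eta=0$, a contradiction.
\end{proof}

\section{The dimension of the failure locus}
In this section we prove Theorems \ref{ample} and \ref{main}.

A \textbf{pair} on $X\subset\PP^r$ consists of a nonzero $F\in I_X(n)$ and a nonzero $\lambda\in H^0(\OO_X(n))^*$ that kills all forms of degree $n$. A pair on a smooth curve $C$ is \textbf{degenerate} if $\lambda(\partial_vF)=0$ for all $v\in H^0(N_C)$.

\begin{thm}\label{nondeg}
Let $s\to\infty$ and $h_n=(1+o(1))N_n$. Let $\Sigma$ be a family as in Theorem \ref{tower}. For large $s$, a general member of $\Sigma$ has no degenerate pair.
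\end{thm}

Assume the contrary. Put $J=\lceil n^2\log n\rceil$, which is $o(s)$ because $s$ has order $n^{r-1}$. Build $X^\circ$ on a general member of $\ZZ_0$, using $K$ pieces in all. Any limit of $\Sigma$ containing $X^\circ$ is an enlargement of it. Suppose a childless piece $R$ misses the support of $\QQ$. For $v\in H^0(N_R(-\Gamma))$, the section $\partial_vF$ then extends by zero to the whole enlargement.

\begin{lem}\label{transfer}
Some limit of $\Sigma$ containing $X^\circ$ has a pair $(F,\lambda)$ such that, for all but boundedly many childless pieces $R$,
\begin{equation}\label{deg}
\lambda(\partial_vF)=0\qquad\text{for all }v\in H^0(N_R(-\Gamma)).
\end{equation}
\end{lem}
\begin{proof}
Let $k'\ge(1-2\e)s$ be the number of childless pieces. Take a general $C_1\in\ZZ_{K-k'}$ and $k'$ general pieces on it. By $(*)$ their union lies in a limit $X$ of $\Sigma$. Also by $(*)$, we can specialize $X$ to an enlargement of $X^\circ$ so that these pieces become the childless ones. Pairs specialize, since $H^1(\OO(n))=0$ on the enlargement. Condition \eqref{deg} specializes on the pieces that miss the support of $\QQ$. So it suffices to prove the statement for $X$.

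Let $X_{\rm cm}$ be $X$ with its zero-dimensional associated points removed. Apply Lemma \ref{excess} to the limits of $X$ and $X_{\rm cm}$, and use semicontinuity. We find that the multiplicities of $X$, the length of $\II_{X_{\rm cm}}/\II_X$, and $h^0(\OO_{X_{\rm cm}}(-1))$ are bounded. On a Cohen--Macaulay curve, $h^0(\OO(-j))$ decreases strictly until it is zero. So $H^0(\OO_{X_{\rm cm}}(-e))=0$ for some bounded $e$.

We also find that $X$ agrees with the nodal union of $C_1$ and the pieces near all but boundedly many of the pieces. Call these pieces \emph{good}, and let $k''=k'-O(1)$ be their number. Let $B\subset X$ consist of the singular points of $C_1$ and the locus where $X$ differs from the union of $C_1$ and the good pieces. Its one-dimensional part has bounded degree.

Choose a flat family $\XX$ over $\CC[[u]]$ with special fibre $X$ whose generic fibre $C$ lies in $\Sigma$ and has a degenerate pair $(F,\lambda)$. Scale $F$ and $\lambda$ so that they are integral with nonzero reductions. After base change we may assume that $C\to\PP^r$ extends to a stable map.

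\emph{Step 1: representing $\lambda$ on a divisor.} Let $P_1\subset\XX$ be a general hypersurface section of degree $n+e$. A section of $\OO_X(n)$ that vanishes on $P_1\cap X$ is supported at the embedded points.

Let $x$ be an embedded point, of length $\ell$. Let $\OO$ be the completed local ring of $\XX$ at $x$, and let $\OO'$ be the ring of functions on its punctured spectrum. The module $\OO'/\OO$ has finite length, and the kernel of $u$ on it has length $\ell$. So it has $\ell$ generators over $\CC[[u]]$. Let $z$ be a general linear function vanishing at $x$. By Cayley--Hamilton, a monic polynomial $p(z)\equiv z^\ell\pmod u$ kills $\OO'/\OO$. The ideal $z^\ell p(z)\OO'\subset z^\ell\OO$ defines a finite flat subscheme $P_x$ of bounded degree. Its special fibre contains the subscheme $z^\ell=0$ of $X$ at $x$, so it detects all sections supported at $x$.

Put $P=P_1\cup\bigcup P_x$. Then $H^0(\OO_\XX(n))\to H^0(\OO_P(n))$ is injective modulo $u$. So $\lambda$ extends to an integral functional on $H^0(\OO_P(n))$. The part of $P$ that specializes into $B$ has degree $O(n)$. The rest consists of disjoint sections through smooth points of $X$.

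\emph{Step 2: duality.} The product $\lambda\,dF$ is a principal part along $P$ with values in $N_C^*\otimes\omega_C$. Since the pair is degenerate, Serre duality gives $\sigma\in H^0(N_C^*\otimes\omega_C(P))$ with this principal part. On $\XX\setminus B$ the conormal and dualizing sheaves are locally free. Suppose that $\sigma$ is integral there. On a good piece, contract its reduction with $v\in H^0(N_R(-\Gamma))$. The result is a differential with poles only on $P$, and the residue theorem gives \eqref{deg}. It remains to prove integrality.

\emph{Step 3: integrality.} This is a version of the comb argument of \cite{GHS}. If $\sigma$ is not integral on $\XX\setminus B$, multiply it by the positive power of $u$ that makes it integral with nonzero reduction $\sigma_0$. Then $\sigma_0$ has no poles on $P\setminus B$. Since $H^0(N_R^*\otimes\omega_R(\Gamma))=0$, it vanishes on every good piece. So $\sigma_0\ne0$ on $C_1$. At a node with a good piece, it is therefore a regular section of $N_X^*|_{C_1}\otimes\omega_{C_1}$. In particular, it kills the tangent to that piece.

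We bound its poles on the normalization $\widetilde C_1\cong\PP^1$. Work on the minimal resolution of the family of stable maps, with dualizing sheaf $\omega$. By the Euler sequence, $\sigma$ has $r+1$ coordinates, which are rational sections of $\mathcal H=\omega(P)\otimes\OO(-1)$. Take one with nonzero reduction on $C_1$. Let $D$ be the union of the components of the special fibre along which it has negative order. Then $D$ lies over $B$. Intersect the divisor of the section with $D$. This shows that the total order of its poles on $\widetilde C_1$, as a section of $\mathcal H$, is at most
$$\deg\mathcal H|_D\le\deg\omega|_D+O(n).$$

The total degree of $\omega$ is $2g-2$. Its degree on each good piece is $r$. Its degree on $\widetilde C_1$ is $(r+2)k''-2+a$, where $a$ counts the branches of nodes over $B$. On any other component its degree is nonnegative, except on boundedly many rational tails. Hence
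$$\deg\omega|_D+a\le2g-2(r+1)k''+O(1)\le4(r+1)\e s+O(1).$$
So each coordinate of $\sigma_0$, as a section of $\omega_{\widetilde C_1}\otimes\OO(-1)$, has at most $4(r+1)\e s+O(n)$ poles. Thus $\sigma_0$ belongs to a variety that depends only on $C_1$ and has dimension at most $8(r+1)^2\e s+O(n)$. For small $\e$ this is less than $k''$.

For a fixed nonzero $\sigma_0$, killing the tangent at an attaching point is a proper condition on a piece, by \S\ref{pieces}. So no such $\sigma_0$ exists for $k''$ general pieces. This contradiction proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nondeg}]
Move each of the $J$ pieces attached to the groups, keeping its set $\Gamma$ fixed, until it meets the last member of its group at a general point $x_j$. Since $N_R(-\Gamma)$ is trivial, the directions of approach can be general. The flat limit is the pinched configuration $X'$ with all types equal to 1. The data of Lemma \ref{transfer} specialize to an enlargement $X\supset X'$ with a pair $(F,\lambda)$. Discard the boundedly many $j$ for which \eqref{deg} failed or the cluster meets the support of $\QQ$.

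Let $u$ be the parameter of the degeneration. Near $x_j$ there are coordinates $\xi_1,\dots,\xi_r$ in which the fixed curve is the $\xi_1$-axis and the moving piece is the $\xi_2$-axis translated to $\xi_3=u$. The section $u\,\partial_vF$, extended by zero, equals $\xi_3\,\partial_vF$ there. It therefore specializes to $(\partial_vF)(x_j)\,\zeta_j$, where $\zeta_j$ spans the nilpotent sections of $\OO_X(n)$ at $x_j$. The value $v(x_j)$ is arbitrary, so \eqref{deg} gives
$$\lambda(\zeta_j)\,dF(x_j)=0.$$

Let $J_1$ be the number of remaining $j$ with $\lambda(\zeta_j)\ne0$. Then $F$ vanishes on the configuration in which these clusters have type 2. Since $r-2\ge2$, Proposition \ref{robust}(1) gives
$$\chi_{X'}(n)+J_1<N_n+E.$$
At the other remaining $j$, delete the embedded points from both $X$ and $X'$. The functional $\lambda$ descends, so the resulting enlargement is not $n$-normal. Proposition \ref{robust}(2) gives
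$$\chi_{X'}(n)-(J-J_1)+O(1)>N_n-E.$$
Hence $J\le2E+O(1)=O(n^2)$, which is false for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ample}]
Let $n_*$ be the least $n\ge2$ with $N_n\ge h_n$. It tends to infinity with $s$. For $n_*-2\le n\le n_*+1$ we have $h_n=(1+o(1))N_n$. Fix such an $n$.

A component of $\Sigma_n(C)$ containing a very ample series gives a family $\Sigma$ that dominates $\mathcal M_g$ and has the same codimension in the Hilbert scheme. By the Gieseker--Petri theorem, the Hilbert scheme is smooth at a general member $C$ of $\Sigma$, with tangent space $H^0(N_C)$. The multiplication map has constant rank on $\Sigma$ near $C$. So the tangent space of $\Sigma$ is annihilated by the image of
$$I_C(n)\otimes H^1(\II_C(n))^*\to H^0(N_C)^*,\qquad F\otimes\lambda\mapsto\big(v\mapsto\lambda(\partial_vF)\big).$$
Both factors are nonzero, and their dimensions differ by $\Delta_n$. By Theorem \ref{nondeg}, the map is injective on either factor once a nonzero element of the other is fixed. So its rank is at least $\Delta_n+1$, and the codimension of $\Sigma$ is exactly $\Delta_n+1$.

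For $n=n_*-2$ and $n=n_*+1$, the number $\Delta_n$ has order $N_n/n$ and exceeds $\rho$. So every very ample series has an injective multiplication map in degree $n_*-2$, and a surjective one in degree $n_*+1$. Injectivity follows in all lower degrees. Surjectivity follows in all higher degrees by Castelnuovo--Mumford regularity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $r=3$ then $\rho=0$, and the result follows from \cite{La,EH87}. Let $r\ge4$. There are finitely many $\rho<r-2$, and every series is very ample. By Theorem \ref{ample}, it remains to show that $\Sigma_n(C)\ne\emptyset$ when $\Delta_n<\rho$. As is done for quadrics in \cite{CGZ}, we show that its Porteous class is nonzero.

For large $s$ we have $G^r_d(C)=W^r_d(C)=:W$. Normalize a Poincar\'e bundle at a point of $C$. Let $\mathcal V$ and $\mathcal E$ be the bundles with fibres $H^0(L)$ and $H^0(L^n)$, so that $\mathrm{ch}\,\mathcal E=h_n-n^2\theta$. For a partition $\mu$ with $|\mu|\le\rho$, the Harris--Tu formula \cite{HT} gives
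$$\frac{\int_Ws_\mu(\mathcal V^*)\,\theta^{\rho-|\mu|}}{\int_W\theta^\rho}=s_\mu(1,\dots,1)\prod_{i=0}^r\frac{(s+r-i)!}{(s+r-i+\mu_i)!}.$$
So, to leading order in $s$, each Chern root of $\mathcal V^*$ may be replaced by $\theta/s$.

Here $N_n=(1+o(1))nrs$. Thus $c_1(\mathcal E-\Sym^n\mathcal V)$ contributes $(nN_n/s-n^2)\theta\sim(r-1)n^2\theta$. For $j\ge2$, the class $\mathrm{ch}_j$ contributes $O(N_nn^j/s^j)\,\theta^j=o(n^{2j})\,\theta^j$. The Porteous class, of codimension $\Delta_n+1\le\rho$, therefore has $\theta$-degree
$$(1+o(1))\,\frac{((r-1)n^2)^{\Delta_n+1}}{(\Delta_n+1)!}\int_W\theta^\rho\ne0.\qedhere$$
\end{proof}

\begin{thebibliography}{CDPR}
\bibitem[AF]{AF} M. Aprodu and G. Farkas, \emph{Koszul cohomology and applications to moduli}, Clay Math. Proc. 14 (2011).
\bibitem[BE]{BE} E. Ballico and Ph. Ellia, \emph{On the existence of curves with maximal rank in $\PP^n$}, J. Reine Angew. Math. 397 (1989).
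\bibitem[BC]{BC} A. Blomenhofer and A. Casarotti, \emph{Nondefectivity of invariant secant varieties}, arXiv:2312.12335; \emph{On defectivity of joins, reducible secants and Fr\"oberg's conjecture}, arXiv:2509.10443.
\bibitem[CJP]{CJP} D. Cartwright, D. Jensen and S. Payne, \emph{Lifting divisors on a generic chain of loops}, Canad. Math. Bull. 58 (2015).
\bibitem[CDPR]{CDPR} F. Cools, J. Draisma, S. Payne and E. Robeva, \emph{A tropical proof of the Brill--Noether theorem}, Adv. Math. 230 (2012).
\bibitem[CR]{CR} I. Coskun and E. Riedl, \emph{Normal bundles of rational curves on complete intersections}, Commun. Contemp. Math. 21 (2019).
\bibitem[CGZ]{CGZ} E. Cotterill, A. Alonso Gonzalo and N. Zhang, \emph{The strong maximal rank conjecture and higher rank Brill--Noether theory}, J. London Math. Soc. 104 (2021).
\bibitem[EH83]{EH83} D. Eisenbud and J. Harris, \emph{Divisors on general curves and cuspidal rational curves}, Invent. Math. 74 (1983).
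\bibitem[EH87]{EH87} D. Eisenbud and J. Harris, \emph{Irreducibility and monodromy of some families of linear series}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987).
\bibitem[Fa]{Fa} G. Farkas, \emph{Higher ramification and varieties of secant divisors on the generic curve}, J. London Math. Soc. 78 (2008).
\bibitem[FJP]{FJP} G. Farkas, D. Jensen and S. Payne, \emph{The Kodaira dimensions of $\overline{\mathcal M}_{22}$ and $\overline{\mathcal M}_{23}$}, arXiv:2005.00622.
\bibitem[FO]{FO} G. Farkas and A. Ortega, \emph{The maximal rank conjecture and rank two Brill--Noether theory}, Pure Appl. Math. Q. 7 (2011).
\bibitem[Go]{Go} G. Gotzmann, \emph{Eine Bedingung f\"ur die Flachheit und das Hilbertpolynom eines graduierten Ringes}, Math. Z. 158 (1978).
\bibitem[GHS]{GHS} T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).
\bibitem[HT]{HT} J. Harris and L. Tu, \emph{Chern numbers of kernel and cokernel bundles}, Invent. Math. 75 (1984).
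\bibitem[HH]{HH} R. Hartshorne and A. Hirschowitz, \emph{Droites en position g\'en\'erale dans l'espace projectif}, Lecture Notes in Math. 961 (1982).
\bibitem[He]{He} X. He, \emph{Lifting divisors with imposed ramifications on a generic chain of loops}, arXiv preprint (2017).
\bibitem[JP]{JP} D. Jensen and S. Payne, \emph{Tropical independence II: The maximal rank conjecture for quadrics}, Algebra Number Theory 10 (2016).
\bibitem[La]{La} E. Larson, \emph{The maximal rank conjecture}, arXiv:1711.04906.
\bibitem[LOTZ]{LOTZ} F. Liu, B. Osserman, M. Teixidor i Bigas and N. Zhang, \emph{The strong maximal rank conjecture and moduli spaces of curves}, Algebra Number Theory 18 (2024).
\bibitem[Ro]{Ro} V. Robu, \emph{The stratified and the strong maximal rank conjecture in $\PP^3$ and $\PP^4$}, arXiv:2605.24612.
\bibitem[Se]{Se} E. Sernesi, \emph{On the existence of certain families of curves}, Invent. Math. 75 (1984).
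\end{thebibliography}
\end{document}
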